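\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\newtheorem*{defn*}{Definition}
\newtheorem*{mainthm*}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\disc}{\operatorname{disc}}
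\newcommand{\an}{\mathrm{an}}
\newcommand{\sep}{\mathrm{sep}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Toric Belyi covers]{Toric Belyi covers and \\ adequate moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Belyi theorem with control of singularities, in every dimension. Let $X$ be a proper variety over a perfect field of characteristic $p$. We show that a dense open subset of $X$ is finite and \'etale over a torus, and has a Galois cover for which the normalization of a smooth projective toric variety is toroidal and maps to $X$. Thus, after one Galois cover, the singularities of $X$ are reduced to toric ones by monomial blow-ups in a single global system of coordinates. The result contains both the existence of alterations and the birational form of Kedlaya's theorem on \'etale covers of tori and affine spaces, realized by the same cover. It exhibits a modification of $X$ as the adequate moduli space of a toroidal Deligne--Mumford stack which is proper, flat and quasi-finite over a toric variety.
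\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Background and motivation}
Jung's approach to a singular variety is to present it as a finite cover of a smooth one, simplify the branch divisor, and normalize. In characteristic $0$, a normal cover branched along a normal crossings divisor is toroidal, and the rest is combinatorics. Bogomolov and Pantev \cite{bp} turned this into a short proof of resolution of singularities.

\medskip\noindent
In characteristic $p$, simplifying the branch divisor is easier than in characteristic $0$. Kedlaya \cite{kedlaya1,kedlaya2} showed that every projective variety over a perfect field is a finite cover of $\PP^d$ branched along one hyperplane. But a wildly ramified cover of a toroidal variety need not be toroidal, and monomial blow-ups of the base need not improve it (Example \ref{example-bad}). For this reason Kedlaya remarks in \cite[\S 3]{kedlaya1} that it is unclear whether the approach of Bogomolov and Pantev says anything about singularities in characteristic $p$. See \cite{piltant} for a study of Jung's method in this setting.

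\medskip\noindent
De Jong's alterations \cite{dejong,dejong2} go in the other direction. They produce a smooth variety, and after a purely inseparable extension of the function field the alteration can be taken to be Galois \cite[Theorem 7.3]{dejong}. They do not present this variety as a cover with a simple branch divisor. The Galois group may have wild stabilizers. The quotient is then no longer a good moduli space of the quotient stack, but it is an adequate moduli space in the sense of Alper \cite{alper}.

\medskip\noindent
We show that, once a Galois cover is allowed, Jung's method works in characteristic $p$ for a suitable projection. The base can even be taken to be toric, which is impossible in characteristic $0$.

\subsection*{The definition and the main theorem}
Let $k$ be a perfect field of characteristic $p>0$ and let $T=\GG_m^d$. If $(Y,U)$ is a toroidal pair, a \emph{monomial} is an \'etale local rational function on $Y$ which is a unit on $U$.

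\begin{defn*}
Let $B$ be a projective toric variety with torus $T$. A finite surjective morphism $Y\to B$ of varieties is a \emph{Belyi cover} if the preimage $U$ of $T$ has the following properties:
\begin{enumerate}[(1)]
\item The morphism $U\to T$ is \'etale.
\item The pair $(Y,U)$ is toroidal.
\item Locally, every monomial on $Y$ has a positive power which is a unit times a character of $T$.
\end{enumerate}
\end{defn*}

\noindent
Condition (3) is a multiplicative counterpart of adequacy for ring homomorphisms \cite[Definition 3.1.1]{alper}. It ensures that the toroidal geometry of $Y$ is governed by the fan of $B$.

\begin{mainthm*}
Let $X$ be an integral proper algebraic space of dimension $d$ over $k$, and let $Z\subsetneq X$ be closed. There exist a dense open subscheme $X^\circ\subseteq X\setminus Z$, a finite \'etale morphism $X^\circ\to T$, and a connected finite \'etale Galois cover $U\to X^\circ$, with group $G$, such that the following holds. Let $B$ be any sufficiently fine smooth projective toric compactification of $T$, and let $Y$ be the normalization of $B$ in $U$. Then:
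\begin{enumerate}[(1)]
\item The morphism $Y\to B$ is a flat Belyi cover. In particular, $(Y,U)$ is toroidal.
\item The morphism $U\to X$ extends to $Y$, and $X'=Y/G\to X$ is birational.
\item The variety $X'$ is the normalization of $B$ in $X^\circ$, and $[Y/G]\to X'$ is an adequate moduli space.
\end{enumerate}
One may require $k(U)$ to contain any given finite separable extension of $k(X)$.
\end{mainthm*}

\noindent
The coordinates of $T$ are rational functions on $X$ itself, and no inseparable extension occurs.

\subsection*{Applications}
Every toroidal blow-up of $Y$ is dominated by the normalized pull-back of a toric blow-up of $B$. The toroidal divisors over $Y$ are exactly the extensions of the monomial divisorial valuations of $k(T)$ (Corollary \ref{cor-divisors}). So one transcendence basis of $k(X)$ determines the entire toroidal structure of the cover.

\medskip\noindent
For moduli problems, we deduce that every integral proper Deligne--Mumford stack over $k$ receives a proper, generically \'etale morphism from a Belyi cover (Corollary \ref{cor-stack}). If one forgets the toric variety and resolves $Y$ combinatorially, what remains is a Galois alteration with no purely inseparable extension (Corollary \ref{cor-smooth}).

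\subsection*{The method and earlier work}
As in de Jong's proof, we fiber $X$ in curves, pass to a stable model, and apply induction to the base. Two further statements are needed.

\medskip\noindent
The main one is a Belyi theorem for families of curves (Theorem \ref{thm-curves}). It produces a single function $s$ whose valuation has nonzero slope along every edge of every stable degeneration of the curve, where the curve is marked at the zeros and poles of $s$ itself. This is what makes the total space finite over a toric variety. The function $s$ is obtained by composing with an additive polynomial. That device is the usual proof of the wild Belyi theorem for one curve \cite{abhyankar,katz}. For one valuation our statement is close to simultaneous semistable reduction for covers \cite{coleman,liu}. The point is to treat all valuations at once. We do so by quasi-compactness of the Riemann--Zariski space, in the manner of Temkin \cite{temkin}.

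\medskip\noindent
The second statement (Proposition \ref{prop-fibration}) chooses the fibration so that a prescribed wild cover has smooth generic fiber and separable points at infinity. It starts from Kedlaya's theorem and uses his trick of adding $p$th powers to coordinates. Nonlinear coordinate changes were used by Achinger \cite{achinger} for the related purpose of controlling Swan conductors at infinity.

\subsection*{Limitations}
The Main Theorem is not a resolution of singularities. The variety $X'$ may have wild quotient singularities, and we do not resolve them, even up to a purely inseparable alteration as asked in \cite[\S 2]{ao}. Also, $Y$ is Galois over $X'$, but we do not claim that it is Galois over $B$.

\section{Conventions}

Throughout, $k$ is a perfect field of characteristic $p>0$. A \emph{variety} is an integral separated $k$-scheme of finite type. A \emph{function field} is a finitely generated extension of $k$. A rational function on a curve over $k$ is \emph{constant} if it is algebraic over $k$.

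\subsection{Toric varieties}
Toric varieties are normal, and their tori are split. A statement holds for all \emph{sufficiently fine} $B$ if it holds for every projective toric variety whose fan refines some fixed complete fan. Every complete fan has a smooth projective refinement. Given finitely many characters $\chi$, every sufficiently fine $B$ has the property that $\chi$ or $\chi^{-1}$ is regular at each of its points. Indeed, it suffices to cut the fan along the hyperplanes $\chi^\perp$.

\subsection{Toroidal pairs}
Let $U$ be a dense open subset of a normal variety $Y$. The pair $(Y,U)$ is \emph{toroidal} if $Y$ is \'etale locally \'etale over a toric variety, with $U$ the preimage of the torus. Equivalently, the log structure defined by $U$ is fine, saturated and log smooth over $k$.

For a geometric point $y$ we write $\oh_y$ for the strict henselization. We write $M_y\subseteq \Frac(\oh_y)^\times$ for the group of \emph{monomials}, that is, of functions which are units on the preimage of $U$. A fractional ideal is \emph{monomial} if it is \'etale locally generated by monomials. We use the following standard facts; see \cite{kato,niziol} and, for curves, \cite[2.23]{dejong}.

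\begin{enumerate}[(T1)]
\item The variety $Y$ is Cohen--Macaulay.
\item If $Y'\to Y$ is the normalized blow-up of a monomial fractional ideal, then $(Y',U)$ is toroidal. For $y'$ over $y$, the group $M_{y'}$ is generated by $M_y$ and the units.
\item Let $\cC\to Y$ be a stable pointed curve which is smooth over $U$. Let $\cC^\circ$ be the complement of the markings in $\cC|_U$. Then $(\cC,\cC^\circ)$ is toroidal. For $z$ over $y$, the group $M_z$ is generated by $M_y$, the units, and one further element $u$ if $z$ is a marked point or a node. At a marked point, $u$ is an equation of the marking. At a node, $u$ comes from an \'etale local equation $uv=\pi$ with $\pi\in\oh_y\cap M_y$.
\end{enumerate}

\subsection{Stable curves}\label{conv-stable}
Let $C$ be a smooth projective geometrically connected curve over a function field $E_0$, with at least three marked points defined over $E_0^{\sep}$. Then there are a finite separable extension $E_1/E_0$, a normal projective variety $S$ with function field $E_1$, and a stable pointed curve over $S$ with generic fiber $C_{E_1}$. This follows from the existence of a projective scheme which is finite over $\overline{\mathcal M}_{g,n}$ and finite \'etale and surjective over $\mathcal M_{g,n}$ \cite[2.24]{dejong}.

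\subsection{Analytic curves}
Let $C$ be a smooth stable pointed curve over a complete algebraically closed field with a nontrivial real valuation. Its stable model defines a \emph{skeleton} $\Sigma\subseteq C^{\an}$. This is a metric graph with one vertex for each component of the special fiber, one edge for each node, and one infinite leg ending at each marked point. The points reducing to a node $uv=\pi$ form the open annulus $|\pi|<|u|<1$, and the edge is parametrized by $|u|$. The following facts are proved in \cite[\S\S 2--4]{bpr}.

\begin{enumerate}[({A}1)]
\item The complement of $\Sigma$ is a disjoint union of open discs. An automorphism of $C$ permuting the marked points preserves $\Sigma$, its vertices and its metric.
\item No point of $\Sigma$ has a neighborhood which is a closed disc without marked points.
\item Let $f$ be a unit on the annulus of an edge, with $|f|$ constant along the edge, and let $\xi$ lie in the interior of the edge. Then $|f-\alpha|(\xi)<|\alpha|$ for some scalar $\alpha$.
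\end{enumerate}

\section{Belyi covers}

\subsection{Toric modifications}

\begin{defn}
A \emph{toroidal model over $T$} is a toroidal pair $(Y,U)$, with $Y$ proper, together with a finite \'etale morphism $U\to T$ satisfying the following condition. For every geometric point $y$ and every $f\in M_y$, there are an integer $n>0$ and a character $\chi$ of $T$ with $f^n/\chi\in\oh_y^\times$.

For a projective toric variety $B$, we write $Y_B$ for the normalization of the closure of $U$ in $Y\times B$.
\end{defn}

\noindent
Thus a Belyi cover is a toroidal model for which $U\to T$ extends to a finite morphism $Y\to B$.

\begin{lem}\label{lem-modify}
Let $(Y,U)$ be a toroidal model over $T$.
\begin{enumerate}[\upshape (1)]
\item For every projective toric variety $B$, the pair $(Y_B,U)$ is a toroidal model over $T$, and $U$ is the preimage of $T$ in $Y_B$.
\item Let $\cI$ be a monomial fractional ideal on $Y$. Then $\cI\oh_{Y_B}$ is invertible for all sufficiently fine $B$.
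\item If $Y\to B_0$ is a Belyi cover and $B$ refines $B_0$, then $Y_B\to B$ is a Belyi cover.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $B$ in projective space by characters $\chi_0,\ldots,\chi_r$. Then $Y_B$ is the normalized blow-up of the monomial fractional ideal $(\chi_0,\ldots,\chi_r)$, so it is a toroidal model by (T2). As $U$ is finite over $T$, it is both closed and dense in the preimage of $T$. This proves (1).

For (2), cover $Y$ by finitely many \'etale neighborhoods on which $\cI$ is generated by monomials $f_i$, and on which a positive power of each $f_i/f_j$ is a unit times a character $\chi_{ij}$. Let $B$ be so fine that one of $\chi_{ij}^{\pm1}$ is regular at each point. Since $Y_B$ is normal, one of $(f_i/f_j)^{\pm1}$ is then regular at each point above the neighborhood. So one of the $f_i$ divides all the others there.

In (3), the variety $Y_B$ is finite over $Y\times_{B_0}B$, and hence over $B$.
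\end{proof}

\subsection{A criterion for finiteness}

\begin{prop}\label{prop-criterion}
Let $(Y,U)$ be a toroidal model over $T$ with the following property.
\begin{enumerate}
\item[$(\star)$] For every integral curve $\Gamma\subseteq Y$, some character of $T$ is a unit at the generic point of $\Gamma$ and is nonconstant on $\Gamma$.
\end{enumerate}
Then $Y_B\to B$ is a Belyi cover for all sufficiently fine $B$.
\end{prop}

\begin{proof}
For $\eta\in Y$, let $\Lambda_\eta$ be the lattice of characters which are units at $\eta$. Since $Y$ is normal, this lattice depends only on the set of boundary divisors through $\eta$. So only finitely many lattices occur. Choose a basis of each. Let $B$ be so fine that, for each basis element $\chi$, one of $\chi^{\pm1}$ is regular at every point of $B$.

Suppose that an integral curve $\Gamma'\subseteq Y_B$ is contracted to a point $b\in B$. As $Y_B\to Y\times B$ is finite, the image of $\Gamma'$ in $Y$ is a curve $\Gamma$. Let $\eta$ be its generic point. By $(\star)$, one of the basis elements $\chi$ of $\Lambda_\eta$ is nonconstant on $\Gamma$, and hence on $\Gamma'$. But one of $\chi^{\pm1}$ is regular at $b$, and is therefore constant on $\Gamma'$. This contradiction shows that the proper morphism $Y_B\to B$ is finite. Now apply Lemma \ref{lem-modify}(1).
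\end{proof}

\begin{example}\label{example-bad}
An \'etale cover of a torus need not extend to a Belyi cover. Consider the cover $z^p-z=(x-1)^{p+1}/y^p$ of $\GG_m^2$. The normalization of $\GG_m\times\A^1$ in it is the hypersurface
\[
w^p-y^{p-1}w=(x-1)^{p+1},\qquad w=yz.
\]
It has an isolated singularity at $x=1$, $y=w=0$. The boundary $y=0$ is unibranch there, whereas a toroidal surface is smooth at such a point. Every sufficiently fine $B$ contains $\GG_m\times\A^1$. By (T2), no projective toric compactification therefore has toroidal normalization in this cover.
\end{example}

\begin{remark}
Over $\bar k$, a connected tame cover of a torus is an isogeny. So the morphism $X^\circ\to T$ of the Main Theorem must be wildly ramified unless the geometric components of $X$ are rational. For the same reason the theorem is false in characteristic $0$.
\end{remark}

\section{Fibrations with separable poles}

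The generic fiber of a fibration in curves need not be smooth, and its points at infinity need not be separable. We avoid both problems by making all the fibers agree to high order at infinity.

\subsection{A uniform form of Krasner's lemma}

\begin{lem}\label{lem-krasner}
Let $A=\bar k[z_1,\ldots,z_{d-1},w]$ and let $R$ be a finite \'etale $A[1/w]$-algebra. There is an integer $r\ge2$ with the following property. Let $(O,\fm)$ be a complete discrete valuation ring, and let $\gamma,\gamma_0\colon A\to O$ be homomorphisms with $0\ne\gamma(w)\in\fm$ and $\gamma\equiv\gamma_0 \pmod{\gamma(w)^r}$. Then
\[
R\otimes_{\gamma}\Frac(O)\cong R\otimes_{\gamma_0}\Frac(O)
\]
as $\Frac(O)$-algebras.
\end{lem}

\begin{proof}
The fiber of $R$ at any closed point is generated by some $\theta\in R$. After multiplying $\theta$ by a power of $w$, its characteristic polynomial $P_\theta$ lies in $A[X]$. The discriminants of these polynomials generate the unit ideal of $A[1/w]$. Hence the ideal which they generate in $A$ contains $w^c$ for some $c\ge0$. Put $r=2c+2$.

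Given $\gamma$ and $\gamma_0$, choose $\theta$ such that $\gamma(\disc P_\theta)$ divides $\gamma(w)^c$. The polynomials $P=\gamma(P_\theta)$ and $P_0=\gamma_0(P_\theta)$ are congruent modulo $(\disc P)^2\fm$. Both have nonzero discriminant, so they present the two algebras in question.

In $S=O[X]/(P)$, the element $P'(X)$ divides $\disc P$. So $P_0'(X)$ is a unit multiple of $P'(X)$, and $P_0(X)\in P_0'(X)^2\fm S$. Newton's method gives a root of $P_0$ in $X+\fm S$, and this root generates $S$ by Nakayama's lemma. We obtain a surjection $O[X]/(P_0)\to S$ between free $O$-modules of the same rank. It is an isomorphism.
\end{proof}

\subsection{The choice of fibration}
We use the following form of \cite[Theorem 1]{kedlaya2}.

\begin{thm}[Kedlaya]\label{thm-kedlaya}
Every variety of dimension $d$ over $k$ has a dense open subset which is finite and \'etale over $\A^d$.
\end{thm}

\begin{prop}\label{prop-fibration}
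Let $X$ be a variety of dimension $d\ge1$, and let $E$ be a finite separable extension of $k(X)$. There are a dense open subset $X_1\subseteq X$ and a finite \'etale morphism $(x_1,\ldots,x_{d-1},t)\colon X_1\to\A^d$ with the following properties.
\begin{enumerate}[\upshape (1)]
\item The normalization of $X_1$ in $E$ is \'etale over $X_1$.
\item Let $K_0=k(x_1,\ldots,x_{d-1})$, and let $C$ be the regular projective curve over $K_0$ with function field $E$. Then the poles of $t$ on $C$ have residue fields separable over $K_0$. In particular, $C$ is smooth over $K_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Shrink $X$ so that its normalization in $E$ is \'etale over it. Theorem \ref{thm-kedlaya} then gives $X_1$ satisfying (1), together with a finite \'etale morphism $(y_1,\ldots,y_{d-1},t)\colon X_1\to\A^d$. If $d=1$ we are done, as $k$ is perfect. Assume $d\ge2$.

Put $w=1/t$ and $z_i=y_i/t$. Over the locus $t\neq0$, the normalization in $E$ defines a finite \'etale $\bar k[z,w,1/w]$-algebra $R$. Let $r$ be as in Lemma \ref{lem-krasner}, and choose $m$ prime to $p$ with $pm-1\ge r$. Set
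\[
A_i=y_i^m-t^m\quad(1\le i<d),\qquad A_d=t^{m-1},
\]
and define
\[
x_i=y_i+A_i^p-t^{(p-1)m}A_{i+1}\qquad(1\le i<d).
\]
The polynomial $x_i$ involves only $y_i,\ldots,y_{d-1},t$. It is monic in $y_i$, and $\partial x_i/\partial y_i=1$. Hence $(x,t)\colon\A^d\to\A^d$ is finite \'etale, and so is $(x,t)\colon X_1\to\A^d$.

Let $\kappa=\bar k(x_1,\ldots,x_{d-1})$, which is separable and algebraic over $K_0$. It suffices to show that the poles of $t$ on $C_\kappa$ are $\kappa$-rational. Put $\zeta_i=z_i^m-1$ for $i<d$, and $\zeta_d=w$. Multiplying the definition of $x_i$ by $w^{pm}$ gives
\begin{equation}\label{eq-infinity}
\zeta_{i+1}=\zeta_i^p+w^{pm-1}z_i-w^{pm}x_i\qquad(1\le i<d).
\end{equation}

Let $O$ be the completed local ring at a pole of $t$ in the function field $\bar k(y,t)$ over $\kappa$. Descending induction on $i$ in \eqref{eq-infinity} shows that $z_i\in O$ and that $\zeta_i$ lies in the maximal ideal. So $z_i$ reduces to an $m$th root of unity $a_i\in\bar k$. At the point $(z,w)=(a,0)$ of $\A^d_\kappa$, the functions $\zeta_1,\ldots,\zeta_d$ are local coordinates, and the right sides of \eqref{eq-infinity} vanish to order at least two. Thus \eqref{eq-infinity} defines a curve which is smooth at this point, with parameter $\tau=\zeta_1$. It follows that $O=\kappa[[\tau]]$, and that
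\[
\zeta_i\equiv\tau^{p^{i-1}}\pmod{w^{pm-1}}\qquad(1\le i\le d).
\]

Let $\gamma\colon\bar k[z,w]\to O$ be the natural map. Modulo $w^{pm-1}$ it agrees with the map $\gamma_0$ defined by
\[
w\mapsto\tau^{p^{d-1}},\qquad z_i\mapsto a_i\bigl(1+\tau^{p^{i-1}}\bigr)^{1/m},
\]
which takes values in $\bar k[[\tau]]$. By Lemma \ref{lem-krasner}, the algebra $R\otimes_\gamma\kappa((\tau))$ is obtained by base change from a finite \'etale $\bar k((\tau))$-algebra. The latter is a product of fields of the form $\bar k((\varpi))$, so the former is a product of fields $\kappa((\varpi))$. These are the completions of $C_\kappa$ at the points above the given pole, and they have residue field $\kappa$.

Finally, $C$ is \'etale over $\A^1_{K_0}$ away from the poles, and a regular curve is smooth at a point with separable residue field.
\end{proof}

\section{Belyi functions for families of curves}

In this section $K_0$ is a function field with algebraic closure $\Omega$. We fix a smooth projective connected curve $C$ over $\Omega$ and a finite separable morphism $t\colon C\to\PP^1_\Omega$. By a \emph{real valuation} we mean a nontrivial real valuation of $\Omega$ which is trivial on $k$. Analytifications are taken over the corresponding completion.

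For $\delta\in\Omega$, the segment $[\delta,\infty]\subseteq\PP^{1,\an}$ consists of $\delta$, $\infty$, and the supremum norms of the closed discs centered at $\delta$. For a finite nonempty set $\Delta\subseteq\Omega$ we put
\[
\cT_\Delta=\bigcup_{\delta\in\Delta}[\delta,\infty].
\]
This tree contains the segment joining any two of its points.

\subsection{One tree for all valuations}
Let $\widetilde C\to\PP^1$ be the Galois closure of $t$, which we again denote by $t$. We mark $\widetilde C$ at all the points above $0$, $1$ and $\infty$. It is then a stable pointed curve.

\begin{prop}\label{prop-tree}
There is a finite set $\Delta\subseteq K_0^{\sep}$, containing $0$ and $1$, such that for every real valuation the skeleton $\widetilde\Sigma$ of $\widetilde C$ satisfies $t(\widetilde\Sigma)\subseteq\cT_\Delta$.
\end{prop}

\begin{proof}
We first find $\Delta$ such that all vertices and all midpoints of edges map to $\cT_\Delta$.

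\medskip\noindent
\emph{Step 1: a subdivided model.} Let $O\supseteq k$ be a valuation ring of $\Omega$, of any rank. It is strictly henselian, and $\widetilde C$ has a stable model over it. The singular locus of this model is finite and unramified over $O$. So it is a disjoint union of schemes $\Spec O/(\pi_j)$ with $\pi_j\ne0$. Write $\pi_j=\varpi_j^2$. These data descend to a finitely generated $k$-subalgebra $A\subseteq O$.

Let $\cC_A$ be the blow-up of the stable curve over $A$ along the subschemes $\Spec A/(\varpi_j)$ of its singular locus. \'Etale locally this is the blow-up of $(u,v,\varpi)$ on $uv=\varpi^2$. Its charts are
\[
u\cdot(\varpi/u)=\varpi,\qquad (u/\varpi)(v/\varpi)=1,\qquad v\cdot(\varpi/v)=\varpi .
\]
Hence $\cC_A$ is a nodal curve over $A$, and its formation commutes with enlarging $A$ inside $\Omega$. For a real valuation whose ring contains $A$, the components of the special fiber correspond to the vertices of $\widetilde\Sigma$ and the midpoints of its edges.

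\medskip\noindent
\emph{Step 2: one separable point for each component.} Let $D$ be a component of the special fiber of $\cC_O$. The local ring at its generic point is a valuation ring. It has the same value group as $O$, and its residue field is transcendental over that of $O$. Both properties are inherited by its restriction to $\Omega(t)$.

Every element of $\Omega(t)^\times$ is a scalar times a product of integer powers of units of the form $(t-\delta)/c$, with $\delta\in\Omega$ and $c\in\Omega^\times$. So one such function
\[
f_D=(t-\delta_D)/c_D
\]
is regular at the generic point of $D$ and nonconstant on $D$.

We may take $\delta_D\in K_0^{\sep}$. To see this, write $\delta=\delta_D$ and $c=c_D$, and choose a power $q>1$ of $p$ with $\delta^q\in K_0^{\sep}$. Every element of $\Omega$ has a $p$-power in $K_0^{\sep}$, so there is a nonzero $\epsilon\in K_0^{\sep}$ with
\[
|\epsilon|\le1,\qquad |\epsilon|\max(1,|\delta|)\le|c|^q.
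\]
A root $\delta'$ of $X^q-\epsilon X-\delta^q$ lies in $K_0^{\sep}$ and satisfies $|\delta'|\le\max(1,|\delta|)$. From $(\delta'-\delta)^q=\epsilon\delta'$ we get $|\delta'-\delta|\le|c|$. Thus replacing $\delta$ by $\delta'$ changes $f_D$ by an element of $O$.

\medskip\noindent
\emph{Step 3: spreading out.} Choose an affine open neighborhood $W_D\subseteq\cC_O$ of the generic point of $D$ on which $f_D$ defines a quasi-finite morphism to $\A^1_O$. After enlarging $A$, the opens $W_D$ and these quasi-finite morphisms are defined over $A$. The complement of $\bigcup_D W_D$ in $\cC_A$ is proper over $A$, and its fiber at the center of $O$ is finite. After inverting an element of $A$ which is a unit in $O$, all of its fibers are finite.

Now take a real valuation whose ring contains $A$. The generic point of each component of the special fiber lies in some $W_D$, and $f_D$ is nonconstant on that component. The corresponding point of $\widetilde\Sigma$ therefore maps to the supremum norm of the disc $|t-\delta_D|\le|c_D|$. This lies on $[\delta_D,\infty]$.

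The valuation rings containing $A$ form an open neighborhood of $O$ in the Riemann--Zariski space of $\Omega/k$. This space is quasi-compact, so finitely many such neighborhoods cover it. Let $\Delta$ consist of $0$, $1$ and the finitely many resulting elements $\delta_D$.

\medskip\noindent
\emph{Step 4: edges and legs.} Fix a real valuation. The skeleton $\widetilde\Sigma$ is a union of closed legs and closed half-edges, a half-edge running from a vertex to a midpoint. Let $I$ be one of these arcs. By the choice of $\Delta$, both of its endpoints map to $\cT_\Delta$.

The distance to the set of vertices is injective on $I$. By (A1) it is invariant under the Galois group of $\widetilde C\to\PP^1$. The fibers of $t$ on $\widetilde C^{\an}$ are Galois orbits, so $t$ is injective on $I$. Hence $t(I)$ is the segment joining the images of the endpoints, and it lies in $\cT_\Delta$.
\end{proof}

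\subsection{Nonzero slopes}

\begin{thm}\label{thm-curves}
There is a finite set $\Delta\subseteq K_0^{\sep}$ with the following property. Let $P\in\Omega[X]$ be a nonzero polynomial vanishing on $\Delta$. Put $s=P(t)$, and mark $C$ at the zeros and poles of $s$. Then there are at least three marked points, and for every real valuation the function $|s|$ is nonconstant on every edge of the skeleton of $C$.
\end{thm}

\begin{proof}
Take $\Delta$ from Proposition \ref{prop-tree}. The points above $0$, $1$ and $\infty$ are marked, so there are at least three. Let $V\supseteq\Delta$ be the set of roots of $P$. Fix a real valuation, and let $\Sigma$ be the skeleton of $C$.

We claim that $t(\Sigma)\subseteq\cT_V$. Let $\xi\in C^{\an}$ satisfy $t(\xi)\notin\cT_V$. The connected component of $t(\xi)$ in $\PP^{1,\an}\setminus\cT_V$ is an open disc $D=\{|t-a|<\rho\}$. Let $D_C$ be the component of its preimage in $C^{\an}$ which contains $\xi$. Let $\widetilde D$ be a component of the preimage of $D_C$ in $\widetilde C^{\an}$.

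By Proposition \ref{prop-tree}, $\widetilde D$ does not meet $\widetilde\Sigma$. By (A1) it lies in an open disc on which $t$ has no pole. On that disc, $t-a$ is a polynomial times a unit of constant absolute value, so the locus $|t-a|<\rho$ is a disjoint union of open discs. Thus $\widetilde D$ is an open disc. Identify it with the open unit disc by a coordinate $\tau$.

Let $H$ be the stabilizer of $\widetilde D$ in the Galois group of $\widetilde C\to C$, so that $D_C=\widetilde D/H$. The norm $\prod_{h\in H}h^*\tau$ is a finite morphism of degree $|H|$ from $\widetilde D$ onto the open unit disc. It factors through $D_C$, and so identifies $D_C$ with the open unit disc. Since $D_C$ contains no marked point, (A2) gives $\xi\notin\Sigma$. This proves the claim.

Suppose now that $|s|$ is constant on an edge, and let $\xi$ be an interior point of it. The function $s$ is a unit on the annulus of the edge. By (A3), there is a scalar $\alpha$ with $|s-\alpha|(\xi)<|\alpha|$. By the claim, $t(\xi)$ is the supremum norm of a closed disc containing a root $\delta$ of $P$. Hence
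\[
|s-\alpha|(\xi)\ge|P(\delta)-\alpha|=|\alpha|,
\]
a contradiction.
\end{proof}

\begin{remark}
Adding zeros to $s$ changes the stable model and creates new edges. The theorem allows \emph{every} $P$ vanishing on $\Delta$, and so controls these new edges as well. This freedom lets us enlarge $\Delta$ to an additive group, so that $P$ creates no ramification.
\end{remark}

\section{Existence of Belyi covers}

\subsection{The induction}

\begin{thm}\label{thm-existence}
Let $X$ be a variety of dimension $d$ with function field $K$, and let $E/K$ be a finite separable extension. There are a dense open subset $X^\circ\subseteq X$, a finite \'etale morphism $X^\circ\to T=\GG_m^d$, and a finite Galois extension $L/K$ containing $E$, such that for all sufficiently fine $B$ the normalization $Y$ of $B$ in $L$ is a Belyi cover of $B$.

Given a projective variety $S$ with function field $E$, one can also arrange that the rational map $Y\dashrightarrow S$ is a morphism.
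\end{thm}

\begin{proof}
The second assertion follows from the first. Write the generic point of $S$ as $(f_0:\cdots:f_r)$ with $f_i\in E^\times$. Shrink $X$ at the outset so that the $f_i$ are units on its normalization in $E$. They are then monomials on $Y$. By Lemma \ref{lem-modify}(2) and (3), they generate an invertible fractional ideal once $B$ is sufficiently fine.

We prove the first assertion by induction on $d$. We may assume that $E/K$ is Galois. If $d=0$, take $L=E$. Suppose that $d\ge1$.

\medskip\noindent
\emph{Step 1: the last coordinate.} Choose $X_1\to\A^d$, $K_0$, $t$ and $C$ as in Proposition \ref{prop-fibration}. The field of constants $E_0$ of the smooth curve $C$ is separable over $K_0$. Embed it in an algebraic closure $\Omega$ of $K_0$, and regard $C$ as a curve over $E_0$.

Apply Theorem \ref{thm-curves} to $t\colon C_\Omega\to\PP^1_\Omega$, obtaining $\Delta\subseteq K_0^{\sep}$. Let $V$ be the $\FF_p$-span of all $K_0$-conjugates of the elements of $\Delta$, and put
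\[
P(X)=\prod_{v\in V}(X-v),\qquad s=P(t).
\]
The finite group $V$ is Galois stable, so $P$ has coefficients in $K_0$ and $s\in K$. The polynomial $P$ is additive and has distinct roots, so $P'$ is a nonzero element of $K_0$. Thus $s\colon C\to\PP^1$ is \'etale over $\A^1$, and its zeros are separable over $K_0$. Its poles are those of $t$, which are separable by Proposition \ref{prop-fibration}(2). Mark $C$ at the zeros and poles of $s$.

\medskip\noindent
\emph{Step 2: the base.} By Section \ref{conv-stable}, there is a finite separable extension $E_1/E_0$ inside $\Omega$ over which $C$ extends to a stable pointed curve over a normal projective model $S_1$ of $E_1$. Choose a dense open subset $X_0\subseteq\A^{d-1}$ so small that:
\begin{enumerate}[(a)]
\item the coefficients of $P$ are regular on $X_0$, and $P'$ is a unit there;
\item the normalization $S_1^\circ$ of $X_0$ in $E_1$ is an open subset of $S_1$ over which the stable curve is smooth;
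\item over $S_1^\circ$, the function $s$ makes the complement of the markings finite \'etale over $S_1^\circ\times\GG_m$.
\end{enumerate}
Apply the induction hypothesis to $X_0$, $E_1$ and $S_1$. We obtain a dense open subset $X_0^\circ\subseteq X_0$ which is finite \'etale over $T_0=\GG_m^{d-1}$, and a Galois extension $L_0/K_0$ containing $E_1$. We also obtain a Belyi cover $Y_0\to B_0$ with function field $L_0$, and a morphism $Y_0\to S_1$. Let $U_0\subseteq Y_0$ be the preimage of $T_0$. Embed $L_0$ in $\Omega$ over $E_1$.

Let $\cC\to Y_0$ be the pull-back of the stable curve, and let $U\subseteq\cC$ be the complement of the markings over $U_0$. The pair $(\cC,U)$ is toroidal by (T3). Put $T=T_0\times\GG_m$, with last coordinate $s$. By (c), $U\to T$ is finite \'etale.

Let $X^\circ\subseteq X_1$ be the locus over $X_0^\circ$ where $s\ne0$. By (a), $X^\circ\to T$ is finite \'etale. The function field $L$ of $\cC$ is the compositum of $E$ and $L_0$. As $E/K$ and $L_0/K_0$ are Galois, so is $L/K$.

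By Proposition \ref{prop-criterion}, it remains to show that $(\cC,U)$ is a toroidal model over $T$ satisfying $(\star)$. Indeed, $\cC_B$ is then normal and finite over $B$, so it is the normalization of $B$ in $L$.

\medskip\noindent
\emph{Step 3: monomials.} Let $z$ be a geometric point of $\cC$ over $y$. Suppose that $z$ is a marked point or a node, and let $u$ be as in (T3). Since $s$ is a unit on $U$, we can write
\begin{equation}\label{eq-slope}
s=\varepsilon\,c\,u^n,\qquad \varepsilon\in\oh_z^\times,\quad c\in M_y,\quad n\in\mathbb Z.
\end{equation}
We claim that $n\ne0$. At a marked point, $n$ is the order of $s$ at one of its zeros or poles on the generic fiber.

At a node $uv=\pi$, embed $\oh_y$ in $\Omega$ compatibly with $L_0$. Choose a discrete valuation ring of $\Frac(\oh_y)$ dominating $\oh_y$, and extend it to a real valuation of $\Omega$. The pull-back of $\cC$ to its valuation ring is the stable model of $C_\Omega$. On the annulus belonging to $z$ we have $|s|=|c|\,|u|^n$. Theorem \ref{thm-curves} now gives $n\ne0$.

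By induction, each element of $M_y$ has a positive power which is a unit times a character of $T_0$. By \eqref{eq-slope}, $u$ has a positive power which is a unit times a character of $T$. By (T3) the same holds for all of $M_z$, at every geometric point $z$. So $(\cC,U)$ is a toroidal model over $T$.

\medskip\noindent
\emph{Step 4: curves.} Let $\Gamma\subseteq\cC$ be an integral curve. Suppose first that its image in $Y_0$ is a curve. Then so is its image in $B_0$, and the generic point of the latter lies in a torus orbit. The coordinate ring of this orbit is spanned by characters of $T_0$ which are units along it. One of them is nonconstant on $\Gamma$.

Otherwise $\Gamma$ is a component of a fiber of $\cC\to Y_0$. The fiber is connected and has a marked point, so $\Gamma$ has a geometric point $z$ which is a marked point or a node. In the second case we interchange $u$ and $v$ if necessary. In both cases $u$ then restricts to a parameter on a branch of $\Gamma$ at $z$.

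With $c$ as in \eqref{eq-slope}, choose $e>0$ and a character $\chi$ of $T_0$ such that $c^e/\chi$ is a unit. The character $s^e/\chi$ of $T$ is a unit times $u^{ne}$. It is therefore a unit at the generic point of $\Gamma$, and it has order $ne\ne0$ on the chosen branch. So it is nonconstant on $\Gamma$. This proves $(\star)$.
\end{proof}

\subsection{Proof of the Main Theorem}
By Chow's lemma \cite[IV.3.1]{knutson}, we may assume that $X$ is a projective variety. Let $E$ be the given extension of $k(X)$, and let $S$ be the normalization of $X$ in $E$. Apply Theorem \ref{thm-existence} to $X\setminus Z$, $E$ and $S$. Put $G=\Gal(L/k(X))$, and let $U\subseteq Y$ be the preimage of $T$. Both $U$ and $X^\circ$ are finite \'etale over $T$, so $U\to X^\circ$ is a finite \'etale Galois cover with group $G$.

If $B$ is smooth, the finite morphism $Y\to B$ is flat by (T1). This gives (1). The morphism $Y\to S\to X$ is $G$-invariant, and $Y/G$ has function field $k(X)$. This gives (2). Finally, $Y/G$ is normal and finite over $B$, so it is the normalization of $B$ in $k(X)$. It is the coarse moduli space of $[Y/G]$, and hence an adequate moduli space by \cite[Proposition 8.2.1]{alper}. \qed

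\subsection{Applications}
Call a divisorial valuation of $k(Y)$ \emph{toroidal} if it is defined by a boundary divisor on the normalized blow-up of a monomial ideal on $Y$.

\begin{cor}\label{cor-divisors}
In the situation of the Main Theorem, the normalized blow-up of any monomial ideal on $Y$ is dominated by the normalization in $U$ of a finer toric variety. A divisorial valuation of $k(U)$ is toroidal if and only if its restriction to $k(T)$ is defined by a boundary divisor of a toric variety.
\end{cor}

\begin{proof}
The first statement is Lemma \ref{lem-modify}(2) and (3). It shows that every toroidal valuation is defined by a boundary divisor of some Belyi cover $Y_{B'}\to B'$. Such a divisor lies over a boundary divisor of $B'$.

Conversely, a given toric divisor appears on some $B'$ refining $B$. The extensions of its valuation are defined by the divisors above it on $Y_{B'}$. By the proof of Lemma \ref{lem-modify}, $Y_{B'}$ is the normalized blow-up of a monomial fractional ideal. Multiplying by the ideal of a large multiple of the pulled-back boundary of the smooth variety $B$ makes this an ideal, without changing the blow-up.
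\end{proof}

\begin{cor}\label{cor-stack}
Let $\cX$ be an integral proper Deligne--Mumford stack over $k$, with coarse moduli space $X$. The Belyi cover of the Main Theorem can be chosen so that $Y\to X$ lifts to a proper, generically \'etale morphism $Y\to\cX$.
\end{cor}

\begin{proof}
By \cite[Th\'eor\`eme 16.6]{lmb}, $\cX$ has a finite, surjective, generically \'etale cover by a scheme. By Chow's lemma there is then a projective variety $S$ with a proper, generically \'etale morphism $S\to\cX$. Over a dense open subset of $X$, the stack $\cX$ is an \'etale gerbe. So $k(S)/k(X)$ is finite and separable. Use this $S$, and $E=k(S)$, in the proof of the Main Theorem.
\end{proof}

\begin{cor}\label{cor-smooth}
In the situation of the Main Theorem, $U$ has a smooth projective $G$-equivariant compactification $\widetilde Y$ with normal crossings boundary which maps to $Y$. In particular, $[\widetilde Y/G]$ is a smooth proper Deligne--Mumford stack whose adequate moduli space is a projective modification of $X$.
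\end{cor}

\begin{proof}
Apply the functorial projective resolution of log regular schemes \cite[Expos\'e VIII, \S 3.4]{ilo} to $(Y,U)$. It is an isomorphism over $U$, and it is $G$-equivariant by functoriality.
\end{proof}

\end{document}
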